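\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{LYT}{Lee--Yang Theorem \cite{LY}}
\newtheorem*{SOK}{Sokal's Bound \cite[Section 5]{Sokal}}
\newtheorem*{OJN}{Theorem of Ott and Jiang--Newman \cite{Ott,JN}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Bq}{\mathcal B_q}
\newcommand{\Kq}{\mathcal K_q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Lee--Yang and $q$-plane zeros on $\Z^d$]{Connectedness of the Lee--Yang and $q$-Plane Zero Loci\\ of the Potts Partition Function on $\Z^d$}
\author{Claude}
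\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exact results on the accumulation sets of the zeros of the Potts partition function on the hypercubic lattice $\Z^d$, of a kind previously available on hierarchical lattices. For the Ising ferromagnet, in every dimension and at every temperature, we prove that (i) the support of the limiting measure of Lee--Yang zeros is a single arc of the unit circle, with no gaps, (ii) the endpoints of the arc depend continuously on the temperature, and (iii) the zeros on a torus of side $n$ are within Hausdorff distance $O(n^{-1}\log n)$ of the arc. It follows that for $d\ge2$ the zeros fill the whole circle exactly when $T\le T_c$. On a periodic lattice with $m$ sites per cell there are at most $m$ arcs. In the complex $q$ plane we prove, for every complex value of the temperature variable $v$, that the accumulation locus $\Bq(v)$ for tori, together with the regions it encloses, is connected. For chromatic zeros and $d\ge2$ this set contains $[0,3]$, so the locus crosses the real axis at a point $q_c\ge3$.
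\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We study the sets on which the zeros of the Potts partition function on $\Z^d$ accumulate in the thermodynamic limit. Two complex variables are considered: the number of states $q$, at a fixed value of the temperature variable $v$, and, for $q=2$, the fugacity $z$ of a magnetic field. In each case we prove a connectedness theorem that holds in all dimensions and at all temperatures.

On hierarchical lattices such sets can be analyzed by iterating an exact renormalization map. For the Diamond Hierarchical Lattice (DHL), Chang, Roeder and Shrock \cite{CRS} studied the real crossings of the $q$-plane locus $\Bq(v)$. They showed that the extreme crossings of the chromatic locus are $0$ and $3$, and noted that $3$ is also the accepted value for the square lattice. They observed as well that, by \cite{WQYQG,YZ}, the boundary between the phases in the $q$ plane is connected when $v=-1$. Chio and Roeder \cite{CR} constructed the limiting measure of chromatic zeros on hierarchical lattices. The zeros in $z$, called Lee--Yang zeros, were described for the DHL by Bleher, Lyubich and Roeder \cite{BLR}, and for the Cayley tree by Chio, He, Ji and Roeder \cite{CHJR}. Recent work in this direction includes \cite{CS,HP,PR}. These lattices serve as models for $\Z^d$, which has no such renormalization map when $d\ge2$.

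The oldest question for $\Z^d$ concerns the Lee--Yang zeros of the Ising ferromagnet. They lie on the unit circle and have a limiting distribution $\nu$ \cite{LY}. It has long been expected that they fill the whole circle for $T\le T_c$, and that for $T>T_c$ they fill a single arc whose endpoints, the Yang--Lee edges, move continuously with $T$. See \cite{KG,Fisher}, and the introduction of \cite{CHJR}, where this appears as part of the open problem of describing $\nu$. The picture follows from an explicit formula when $d=1$ \cite{LY}, and it was proved at sufficiently low temperature by Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK}. Ott \cite{Ott} and Jiang and Newman \cite{JN} showed that there is a gap around $z=1$ exactly when $T>T_c$. To our knowledge, further gaps had not been excluded in any dimension $d\ge2$ outside the low-temperature regime. Such gaps do occur for chains with periodic or aperiodic couplings \cite{BGP,BG}.

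Our main result, Theorem \ref{THM:LY}, proves the expected description of the support of $\nu$ in full, with estimates that are uniform in the temperature. Theorem \ref{THM:PER} is a gap-labelling theorem for all periodic ferromagnets. Theorem \ref{THM:Q} is the counterpart in the $q$ plane. It shows that the locus $\Bq(v)$ for tori, with its enclosed regions filled in, is connected, and that the chromatic locus reaches at least as far as $q=3$.

The proofs combine two facts. On a torus of side $n$, the first $n-1$ moments of the Lee--Yang zeros are \emph{exactly} those of $\nu$. Also, the number $n^d$ of zeros is only polynomial in $n$. If the support of $\nu$ splits into two pieces, then polynomials of degree less than $n$ separate them with an exponentially small error. So the mass of a piece, multiplied by $n^d$, is exponentially close to an integer for every large $n$. This forces the mass itself to be an integer, that is, $0$ or $1$.

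The ingredients have a history. That the moments of the zeros are given by cluster coefficients goes back to \cite{LY}; for chromatic and other graph polynomials see \cite{AH,CF}. The kernel in Lemma \ref{LEM:COMPARE} is due to Dolph \cite{Dolph}. That an equal-weight quadrature formula constrains the mass of short intervals is a classical idea of Bernstein; see \cite{GP}. Propagating a high-order agreement of series through a zero-free region is the basis of Barvinok's interpolation method \cite{Barvinok}. Our conclusion resembles the quantization of magnetization plateaus in spin chains \cite{LSM,OYA}.

The plan of the paper is the following. Sections \ref{background} and \ref{tori} introduce the partition functions and prove the agreement of moments on tori. Section \ref{analysis} contains the tools from analysis. The results in the $z$ plane and in the $q$ plane are stated in Sections \ref{zplane} and \ref{qplane}, and proved in Section \ref{proofs}. Section \ref{conclusions} lists what remains open.

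\section{Background from Graph Theory and Statistical Physics}\label{background}

Let $G=(V,E)$ be a finite simple graph. Its Potts partition function is
\begin{equation}\label{cluster}
Z(G,q,v)=\sum_{A\subseteq E}q^{k(A)}v^{|A|},
\end{equation}
where $k(A)$ is the number of components of $(V,A)$. For a positive integer $q$ this equals
\[
\sum_{\sigma:V\to\{1,\dots,q\}}\ \prod_{xy\in E}\bigl(1+v\,\delta_{\sigma(x),\sigma(y)}\bigr).
\]
The ferromagnet corresponds to $v\ge0$ and the antiferromagnet to $-1\le v\le0$. Infinite temperature is $v=0$, and $v=-1$ gives the chromatic polynomial. As a polynomial in $q$, $Z(G,q,v)$ is monic of degree $|V|$ and vanishes at $q=0$.

\begin{SOK}
For every $\Delta$ and every $v\in\C$ there is $R<\infty$ such that all zeros of $Z(G,\cdot,v)$ satisfy $|q|\le R$ whenever $G$ has maximum degree at most $\Delta$.
\end{SOK}

Now take $q=2$ and $v\ge0$, and give a weight $z=e^{-H}$ to each site in the second state. Dividing by $(1+v)^{|E|}$ gives the Ising partition function
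\begin{equation}\label{ising}
L(G,z)=\sum_{S\subseteq V}z^{|S|}\,t^{|\partial S|},\qquad t=\frac1{1+v}\in(0,1],
\end{equation}
where $\partial S$ is the set of edges with exactly one end in $S$. This polynomial is real, monic of degree $|V|$, and palindromic. In particular it vanishes at $z=-1$ when $|V|$ is odd.

\begin{LYT}
If $0\le t_e\le1$ for all $e\in E$, and $|z_x|<1$ for all $x\in V$, then
\[
\sum_{S\subseteq V}\ \prod_{e\in\partial S}t_e\prod_{x\in S}z_x\ne0 .
\]
Consequently all zeros of $L(G,z)$ lie on the unit circle $\T$.
\end{LYT}

Let $\Lambda_n\subset\Z^d$ be a cube with $n$ sites per side and free boundary conditions. For real $H$, the reduced free energy is
\[
f(H)=\frac H2+\lim_{n\to\infty}n^{-d}\log L(\Lambda_n,e^{-H}).
\]
For $d\ge2$, let $v_c\in(0,\infty)$ be the value of $v$ at the critical temperature $T_c$, so that $T\le T_c$ means $v\ge v_c$. For example, $v_c=\sqrt2$ when $d=2$. The next result is used only in part (v) of Theorem \ref{THM:LY}.

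\begin{OJN}
Let $d\ge2$. Let $r(v)\ge0$ be the radius of the largest open disc about $H=0$ to which $f$ extends holomorphically. Then $r(v)>0$ if and only if $v<v_c$. Moreover, the smallest modulus of a zero of $H\mapsto L(\Lambda_n,e^{-H})$ decreases to $r(v)$ as $n\to\infty$.
\end{OJN}

\section{Toroidal Graphs and the Lattice $\Z^d$}\label{tori}

A \emph{torus} is a Cartesian product $G$ of $d$ cycles, of lengths $n_1,\dots,n_d\ge3$. We write
\[
N=n_1\cdots n_d,\qquad \ell=\min_i n_i .
\]
The torus with all sides equal to $n$ is denoted $G_n$. Zeros are always counted with multiplicity.

\begin{lemma}\label{LEM:LOCAL}
Fix $d$ and $v$. There are numbers $a_k$ and $b_k$, independent of the torus $G$, such that
\begin{align}
\frac1N\sum_{\zeta:\,L(G,\zeta)=0}\zeta^{-k}&=a_k\qquad\text{for }1\le k<\ell\quad(v\ge0),\label{momL}\\
\frac1N\sum_{\zeta:\,Z(G,\zeta,v)=0}\zeta^{k}&=b_k\qquad\text{for }1\le k<\ell/2\quad(v\in\C).\label{momZ}
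\end{align}
\end{lemma}

\begin{proof}
For $U\subseteq V$ we define a polynomial $F_U(x)$ with constant term $1$. In the first case $x=z$ and
\[
F_U=\sum_{S\subseteq U}x^{|S|}\,t^{\,2d|S|-2e(S)},
\]
where $e(S)$ is the number of edges inside $S$. In the second case $x=1/q$ and
\[
F_U=q^{-|U|}Z(G[U],q,v)=\sum_{A\subseteq E(G[U])}v^{|A|}x^{{\rm rk}(A)},
\]
where ${\rm rk}(A)$ is the number of edges in a maximal forest of $A$. Thus $F_V$ is $\prod(1-x/\zeta)$ in the first case and $\prod(1-x\zeta)$ in the second. The left sides of (\ref{momL}) and (\ref{momZ}) are therefore $-k/N$ times the coefficient of $x^k$ in the formal series $\log F_V$.

Put
\[
\varphi(U)=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}\log F_{U'},\qquad\text{so that}\qquad
\log F_V=\sum_{U\subseteq V}\varphi(U).
\]
The series $\varphi(U)$ depends only on the induced graph $G[U]$. It vanishes if $G[U]$ is disconnected, because $F_U$ is multiplicative over components.

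Expand $\log F_U$ in powers of $F_U-1$. By inclusion--exclusion, $\varphi(U)$ consists of those products of terms, indexed by sets $S_i$ or $A_i$, whose vertices together make up exactly $U$. In the first case such a product has degree $\sum|S_i|\ge|U|$. In the second it has degree $\sum{\rm rk}(A_i)\ge{\rm rk}(\bigcup A_i)\ge|U|/2$. So, in the stated ranges of $k$, only connected sets with $|U|<\ell$ contribute to the coefficient of $x^k$.

Such a set omits some value of each coordinate. It therefore lifts to a connected subset of $\Z^d$ with an isomorphic induced graph. Conversely, a connected subset of $\Z^d$ with fewer than $\ell$ sites projects isomorphically to $G$. Hence, for each $u\in V$, the connected sets $U\ni u$ with $|U|<\ell$ correspond bijectively to the connected sets $\tilde U\subset\Z^d$ with $0\in\tilde U$ and $|\tilde U|<\ell$. Writing $\sum_U=\sum_u\sum_{U\ni u}|U|^{-1}$, we find that the coefficient of $x^k$ in $N^{-1}\log F_V$ is the coefficient of $x^k$ in $\sum_{\tilde U\ni0}\varphi(\tilde U)/|\tilde U|$. This does not depend on $G$.
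\end{proof}

For $v\ge0$, let $\nu_n$ be the probability measure on $\T$ giving mass $n^{-d}$ to each zero of $L(G_n,z)$. By (\ref{momL}) and complex conjugation, each Fourier coefficient of $\nu_n$ is eventually constant. So $\nu_n$ converges weakly to a probability measure $\nu$, invariant under conjugation, and
\begin{equation}\label{quad}
\int p\,d\nu_n=\int p\,d\nu\qquad\text{for every trigonometric polynomial $p$ of degree less than $n$.}
\end{equation}
We call $\nu$ the \emph{Lee--Yang measure} of $\Z^d$.

The cubes $\Lambda_n$ give the same limit. Indeed, for $0<z<1$ the ratio $L(G_n,z)/L(\Lambda_n,z)$ lies between $t^{dn^{d-1}}$ and $1$. Any weak limit of the zero measures of the cubes therefore gives the same values as $\nu$ to $\int\log|1-z/\zeta|$ for $0<z<1$. These values determine a conjugation-invariant measure on $\T$.

\section{Rigorous Results from Analysis}\label{analysis}

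\subsection{Measures with common moments}
Distances on $\T$ are measured by arc length. For a closed set $A\subseteq\T$, let $A^\delta$ be its closed $\delta$-neighborhood, and put $B(\zeta,\delta)=\{\zeta\}^\delta$.

\begin{lemma}\label{LEM:COMPARE}
Let $\mu$ and $\mu'$ be probability measures on $\T$ that agree on trigonometric polynomials of degree at most $k$, where $k\ge1$. Then for every closed $A\subseteq\T$ and every $\delta>0$,
\[
\mu(A)\le\mu'(A^\delta)+8(2k+1)e^{-k\delta/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $A\neq\emptyset$ and $\delta<\pi$. Put $a=\delta/2$. With $T_k$ the Chebyshev polynomial, let
\[
P(\theta)=T_k\left(\frac{\cos(\theta/2)}{\cos(a/2)}\right)^2 .
\]
Since $T_k^2$ is even, $P$ is a nonnegative trigonometric polynomial of degree $k$. We have $P\le1$ for $a\le|\theta|\le\pi$. Since $1/\cos(a/2)\ge\cosh(a/2)$, we also have $P(0)\ge\cosh^2(ka/2)\ge e^{ka}/4$.

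Each Fourier coefficient of $P$ is at most its mean $\overline P$ in modulus, so $\overline P\ge P(0)/(2k+1)$. The probability measure $P(\theta)\,d\theta/(2\pi\overline P)$ thus gives mass at most
\[
\varepsilon=4(2k+1)e^{-ka}
\]
to $\{|\theta|\ge a\}$. Let $p$ be its convolution with the indicator function of $A^a$. Then $p$ is a trigonometric polynomial of degree at most $k$, with $0\le p\le1$ everywhere, $p\ge1-\varepsilon$ on $A$, and $p\le\varepsilon$ outside $A^\delta$. Hence
\[
\mu(A)\le\int p\,d\mu+\varepsilon=\int p\,d\mu'+\varepsilon\le\mu'(A^\delta)+2\varepsilon.\qedhere
\]
\end{proof}

\subsection{Quantization of mass}

\begin{lemma}\label{LEM:INTEGER}
If $\kappa\in\C$ and $\dist(n^d\kappa,\Z)\to0$ as $n\to\infty$, then $\kappa\in\Z$.
\end{lemma}

\begin{proof}
The $d$-th difference of the sequence $n^d\kappa$ is the constant $d!\,\kappa$, so $d!\,\kappa\in\Z$. For $n\equiv1\pmod{d!}$ we then have $n^d\kappa-\kappa\in\Z$. Let $n\to\infty$ along these values.
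\end{proof}

\begin{proposition}\label{PROP:LABEL}
Let $\mu$ be a probability measure on $\T$, let $m,d\ge1$ be integers, and let $\rho>0$. Suppose that for every large $n$ there is an average $\mu_n$ of $mn^d$ point masses on $\T$ that agrees with $\mu$ on trigonometric polynomials of degree at most $\rho n$. Then $\supp\mu$ has at most $m$ connected components, and the mass of each is a multiple of $1/m$.
\end{proposition}

\begin{proof}
Suppose that $\supp\mu$ is the disjoint union of two nonempty closed sets $A$ and $A'$. Fix $\delta>0$ such that $A^\delta$ and $(A')^\delta$ are disjoint. By Lemma \ref{LEM:COMPARE} there are $\varepsilon_n$, tending to zero exponentially fast, with
\[
\mu(A)\le\mu_n(A^\delta)+\varepsilon_n,\qquad
1-\mu(A)=\mu(A')\le1-\mu_n(A^\delta)+\varepsilon_n .
\]
Thus $|\mu(A)-\mu_n(A^\delta)|\le\varepsilon_n$. Since $mn^d\mu_n(A^\delta)$ is an integer,
\[
\dist\bigl(mn^d\mu(A),\Z\bigr)\le mn^d\varepsilon_n\longrightarrow0 .
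\]
Lemma \ref{LEM:INTEGER} gives $m\mu(A)\in\Z$. Also $\mu(A)>0$, because $A$ is a nonempty relatively open subset of the support.

It follows that a partition of $\supp\mu$ into nonempty closed sets has at most $m$ parts. In a partition with the largest possible number of parts, every part is connected.
\end{proof}

\subsection{Propagation of smallness}
We will use the two-constants theorem in the following standard form; see \cite[Section 4.3]{Ransford}. Let $U\subseteq\C$ be a bounded domain, $D_0\subset U$ a closed disc and $D\subset U$ a compact set. Then there is $\alpha\in(0,1]$ such that every bounded holomorphic function $h$ on $U$ satisfies
\begin{equation}\label{twoconst}
\sup_D|h|\le\Bigl(\sup_{D_0}|h|\Bigr)^{\alpha}\Bigl(\sup_U|h|\Bigr)^{1-\alpha}.
\end{equation}

\section{Zeros in the $z$ Plane for the Ising Ferromagnet}\label{zplane}

The following theorem is our main result. The constants $C_d$ and $c_d$ are positive and depend only on $d$.

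\begin{theorem}\label{THM:LY}
Let $d\ge1$ and $v\ge0$, and let $\nu$ be the Lee--Yang measure of $\Z^d$.
\begin{itemize}
\item[(i)] There is $\theta_e(v)\in[0,\pi]$ such that
\[
\supp\nu=\{e^{i\theta}:\ \theta_e(v)\le|\theta|\le\pi\}.
\]
\item[(ii)] For every $n\ge3$, the Hausdorff distance between this arc and the set of zeros of $L(G_n,z)$ is at most $C_d\,n^{-1}\log n$.
\item[(iii)] For $v>0$, $\zeta\in\supp\nu$ and $0<r<1/2$,
\[
c_d\left(\frac{r}{\log(1/r)}\right)^{d}\le\nu\bigl(B(\zeta,r)\bigr)\le\frac{\log(2+2/v)}{\log(1/(2r))}.
\]
\item[(iv)] The function $\theta_e$ is continuous on $[0,\infty)$, and $\theta_e(0)=\pi$.
\item[(v)] If $d\ge2$, then $\supp\nu=\T$ if and only if $v\ge v_c$. The zeros for the free cubes $\Lambda_n$ all lie in the arc, and they converge to it in the Hausdorff metric.
\end{itemize}
\end{theorem}

By (i) and (iii), for $v>0$ the integrated density of zeros is continuous and strictly increasing along the arc. For $d\ge2$ and $T\le T_c$, every purely imaginary field is a limit of a positive fraction of the zeros, in the sense that each of its neighborhoods has positive $\nu$-measure. For $T>T_c$ the only zero-free passage between $|z|<1$ and $|z|>1$ is the gap around $z=1$, and this gap closes continuously as $T\searrow T_c$.

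The absence of further gaps reflects the fact that $\Z^d$ has one site per cell. By a \emph{periodic ferromagnet with $m$ sites per cell} we mean a locally finite simple graph $\mathcal L$, on which $\Z^d$ acts freely by automorphisms with $m$ orbits of vertices, together with invariant edge weights $t_e\in(0,1]$. For large $n$ the quotient $\mathcal L_n=\mathcal L/(n\Z)^d$ is a simple graph with $mn^d$ vertices. Its partition function is (\ref{ising}) with $t^{|\partial S|}$ replaced by $\prod_{e\in\partial S}t_e$.

\begin{theorem}\label{THM:PER}
For a periodic ferromagnet with $m$ sites per cell, the normalized zero measures of $\mathcal L_n$ converge weakly. The support of the limit has at most $m$ connected components, and the mass of each is a multiple of $1/m$. If $m=1$, the support is $\{e^{i\theta}:\theta_e\le|\theta|\le\pi\}$ for some $\theta_e\in[0,\pi]$.
\end{theorem}

The case $m=1$ covers the triangular, body-centered cubic and face-centered cubic lattices, and every translation-invariant ferromagnetic pair interaction of finite range on $\Z^d$. For $m=2$ there can be two components, as a periodic array of disjoint edges shows.

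\section{Zeros in the $q$ Plane}\label{qplane}

Fix $d\ge1$ and $v\in\C$. Call a torus \emph{balanced} if all its sides are at most $3\ell$. Let $\Bq(v)$ be the set of all limits of zeros of $Z(G,\cdot,v)$ along sequences of balanced tori with $\ell\to\infty$. Unlike \cite{CRS}, we do not discard isolated limit points. The set $\Bq(v)$ contains $0$, and it is compact by Sokal's bound.

Let $\Omega$ be the unbounded component of $\C\setminus\Bq(v)$. This is the disordered phase, which contains all large $q$. The \emph{filled locus}
\[
\Kq(v)=\C\setminus\Omega
\]
consists of $\Bq(v)$ and the regions that it encloses. Its boundary is contained in $\Bq(v)$.

\begin{theorem}\label{THM:Q}
Let $d\ge1$ and $v\in\C$.
\begin{itemize}
\item[(i)] There is a single-valued, nowhere vanishing holomorphic function $W$ on $\Omega$, with $W(q)/q\to1$ as $q\to\infty$, having the following property. For each compact $D\subset\Omega$ there is $c>0$ such that, for balanced tori,
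\[
Z(G,q,v)=W(q)^N\bigl(1+O(e^{-c\ell})\bigr)\qquad\text{uniformly on $D$.}
\]
\item[(ii)] The filled locus $\Kq(v)$ is connected.
\item[(iii)] If $v$ is real, then $\Kq(v)\cap\R$ is an interval $[q_-(v),q_c(v)]$. It contains $0$, and its endpoints belong to $\Bq(v)$.
\item[(iv)] If $d\ge2$, then $[0,3]\subseteq\Kq(-1)$. In particular, the chromatic zeros of tori accumulate at a real point $q_c(-1)\ge3$.
\end{itemize}
\end{theorem}

For $d=1$ one has $Z=(q+v)^n+(q-1)v^n$, so that $\Kq(v)$ is the disc $|q+v|\le|v|$ and $W=q+v$. Part (ii) stands in contrast with strips of finite width and free boundary conditions, whose loci typically consist of several disjoint arcs \cite{RST}. For the square lattice, part (iv) proves one inequality in the accepted identity $q_c=3$ \cite{ST,CRS}.

\section{Proofs of Theorems \ref{THM:LY}, \ref{THM:PER} and \ref{THM:Q}}\label{proofs}

\subsection{Proof of Theorem \ref{THM:LY}}
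Let $X_n$ be the set of zeros of $L(G_n,z)$. For $n\ge3$ put
\[
\delta_n=\frac{2}{n-1}\log\bigl(32n(2n)^d\bigr),\qquad
\Delta_n=\sum_{j\ge0}\delta_{2^jn}.
\]
Then $\delta_n\le\Delta_n\le C_d\,n^{-1}\log n$ for a suitable $C_d$. By (\ref{quad}), the measures $\nu$, $\nu_n$ and $\nu_{2n}$ agree on trigonometric polynomials of degree at most $n-1$. Lemma \ref{LEM:COMPARE} shows that any two of them, $\mu$ and $\mu'$, satisfy
\begin{equation}\label{compare}
\mu'\bigl(B(\zeta,\delta_n)\bigr)\ge\mu(\{\zeta\})-\tfrac12(2n)^{-d}\qquad\text{for all }\zeta\in\T .
\end{equation}

\smallskip\noindent{\bf Part (ii).}
Taking $\mu=\nu_n$ and $\mu'=\nu$ in (\ref{compare}) gives
\begin{equation}\label{mass}
\nu\bigl(B(\zeta,\delta_n)\bigr)\ge\tfrac12n^{-d}\qquad\text{for all }\zeta\in X_n .
\end{equation}
Hence $X_n\subseteq(\supp\nu)^{\delta_n}$.

Taking $\mu=\nu_{2n}$ and $\mu'=\nu_n$ shows that $\nu_n(B(\zeta,\delta_n))>0$ for all $\zeta\in X_{2n}$. Hence $X_{2n}\subseteq X_n^{\delta_n}$. By iteration, every $\nu_{2^jn}$ is supported in the closed set $X_n^{\Delta_n}$. So is their weak limit:
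\begin{equation}\label{cover}
\supp\nu\subseteq X_n^{\Delta_n}.
\end{equation}
Thus the Hausdorff distance between $X_n$ and $\supp\nu$ is at most $\Delta_n$.

\smallskip\noindent{\bf Part (i).}
By (\ref{quad}), Proposition \ref{PROP:LABEL} applies with $m=1$. So $\supp\nu$ is connected. Since $-1\in X_n$ for every odd $n$, (\ref{mass}) shows that $-1\in\supp\nu$. A closed connected subset of $\T$ that contains $-1$ and is invariant under conjugation has the stated form.

\smallskip\noindent{\bf Part (iii).}
Let $\zeta\in\supp\nu$. By (\ref{cover}) and (\ref{mass}), $\nu(B(\zeta,2\Delta_n))\ge\frac12n^{-d}$ for all $n\ge3$. If $C$ is large enough in terms of $d$, then $n=\lceil Cr^{-1}\log(1/r)\rceil$ satisfies $n\geq3$ and $2\Delta_n\le r$ for all $0<r<1/2$. This gives the lower bound.

For the upper bound we use a logarithmic potential, as Craig and Simon did for the density of states \cite{CraigSimon}. Fix $|z|<1$. For a set $U$ of vertices of $G_n$, let $F_U=\sum_{S\subseteq U}z^{|S|}t^{|\partial S|}$, with $\partial S$ taken in $G_n$. This is the polynomial of the Lee--Yang Theorem for the graph $G_n[U]$, evaluated at $z_x=zt^{b(x)}$, where $b(x)$ is the number of neighbors of $x$ outside $U$.

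Fix $x\in U$ and regard $z_x$ as a free variable. The polynomial has the form $F_{U\setminus\{x\}}+\beta z_x$, and it does not vanish for $|z_x|<1$. Therefore $|\beta|\le|F_{U\setminus\{x\}}|$, and
\[
|F_U|\ge\bigl(1-|z|\,t^{b(x)}\bigr)\,|F_{U\setminus\{x\}}| .
\]
Remove the vertices of $G_n$ one at a time, so that each vertex after the first has a neighbor that was removed earlier. We obtain $|L(G_n,z)|\ge(1-|z|)(1-t)^{n^d-1}$. Letting $n\to\infty$,
\[
\int\log|z-\xi|\,d\nu(\xi)\ge\log(1-t)\qquad(|z|<1).
\]
Now take $z=(1-r)\zeta$. Then $|z-\xi|\le2r$ on $B(\zeta,r)$, and $|z-\xi|\le2$ on all of $\T$. So
\[
\log(1-t)\le\nu\bigl(B(\zeta,r)\bigr)\log(2r)+\log2 .
\]
Since $2/(1-t)=2+2/v$, this is the upper bound.

\smallskip\noindent{\bf Part (iv).}
The distance from $1$ to $X_n$ is a continuous function of $v$, because $L(G_n,z)$ is monic with coefficients continuous in $v$. By (ii) it differs from $\theta_e(v)$ by at most $\Delta_n$, for every $v$. So $\theta_e$ is a uniform limit of continuous functions. For $v=0$ we have $L(G_n,z)=(1+z)^{n^d}$, whence $\theta_e(0)=\pi$.

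\smallskip\noindent{\bf Part (v).}
We claim that $\theta_e(v)=r(v)$. The function
\[
u(H)=\frac{{\rm Re}\,H}{2}+\int\log|1-e^{-H}/\xi|\,d\nu(\xi)
\]
is subharmonic on $\C$, is invariant under conjugation, and equals $f$ at real $H\ne0$. Its Laplacian has support $\{H:e^{-H}\in\supp\nu\}$, a subset of the imaginary axis. So $u$ is harmonic for $|H|<\theta_e$, and there it is the real part of a holomorphic extension of $f$. Thus $r(v)\ge\theta_e$.

Conversely, suppose that $f$ extends holomorphically to a disc about $0$. By the identity theorem, ${\rm Re}\,f=u$ on both open half-discs ${\rm Re}\,H\ne0$. So $u$ is harmonic in the disc as a distribution, and the radius of the disc is at most $\theta_e$. This proves the claim.

The theorem of Ott and Jiang--Newman now shows that $\theta_e=0$ exactly when $v\ge v_c$, and that the zeros for $\Lambda_n$ lie in the arc. Their normalized counting measures converge to $\nu$, whose support is the whole arc. Hence they converge to the arc in the Hausdorff metric.
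\qed

\subsection{Proof of Theorem \ref{THM:PER}}
Place $\mathcal L$ periodically in $\R^d$. Its edges have bounded length. So there is $\rho>0$ such that, for large $n$, the projection $\mathcal L\to\mathcal L_n$ maps every ball of radius $\rho n+1$ in the graph metric isomorphically onto the corresponding ball of $\mathcal L_n$, preserving the weights.

Repeat the first case of the proof of Lemma \ref{LEM:LOCAL}, with
\[
F_U=\sum_{S\subseteq U}z^{|S|}\prod_{e\in\partial S}t_e
\]
and $\partial S$ taken in $\mathcal L_n$. For $k\le\rho n$, the coefficient of $z^k$ in $\log F_V$ involves only connected sets with at most $\rho n$ sites. Those containing a given vertex lift bijectively to $\mathcal L$, together with their incident edges. Each of the $m$ orbits has $n^d$ representatives in $\mathcal L_n$. So the coefficient is $n^d$ times a number independent of $n$.

By the Lee--Yang Theorem the zeros lie on $\T$. Their normalized counting measures therefore converge to a conjugation-invariant measure $\mu$, and agree with $\mu$ in degrees at most $\rho n$. Proposition \ref{PROP:LABEL} now gives the bound on the components and the quantization of their masses.

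If $m=1$, then $-1$ is a zero for every large odd $n$. Lemma \ref{LEM:COMPARE} gives $\mu(B(-1,\delta))>0$ for each $\delta>0$. So the support contains $-1$, and it has the stated form.
\qed

\subsection{Proof of Theorem \ref{THM:Q}}
All tori in this proof are balanced, so $N\le(3\ell)^d$. Choose $R\ge1$ as in Sokal's bound, for degree $2d$.

\smallskip\noindent{\bf Part (i).}
Put
\[
g_G(q)=\frac{\partial_qZ(G,q,v)}{N\,Z(G,q,v)}=\frac1N\sum_\zeta\frac1{q-\zeta},\qquad
g(q)=\frac1q+\sum_{k\ge1}\frac{b_k}{q^{k+1}} .
\]
By (\ref{momZ}) we have $|b_k|\le R^k$, and $|g_G-g|=O(2^{-\ell/2})$ uniformly for $|q|\ge2R$.

By the definition of $\Bq(v)$, the zeros stay a positive distance from any given compact subset of $\Omega$ once $\ell$ is large. The functions $g_G$ are then uniformly bounded on that set. By Vitali's theorem, $g$ extends holomorphically to $\Omega$ and $g_G\to g$ locally uniformly. Apply (\ref{twoconst}) to $g_G-g$, on a relatively compact subdomain of $\Omega$, with $D_0\subset\{|q|>2R\}$. This shows that on each compact subset of $\Omega$ there is $c>0$ with
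\begin{equation}\label{expclose}
|g_G-g|=O(e^{-c\ell}).
\end{equation}

For a cycle $\gamma$ in $\Omega$, put $\kappa(\gamma)=\frac1{2\pi i}\int_\gamma g\,dq$, and let $\ind_\gamma$ denote its winding number. By (\ref{expclose}),
\[
\sum_\zeta\ind_\gamma(\zeta)=N\kappa(\gamma)+O(Ne^{-c\ell}).
\]
The left side is an integer. Taking $G=G_n$ and applying Lemma \ref{LEM:INTEGER}, we get $\kappa(\gamma)\in\Z$. It follows that
\begin{equation}\label{count}
\sum_\zeta\ind_\gamma(\zeta)=N\kappa(\gamma)\qquad\text{for every balanced torus with $\ell$ large.}
\end{equation}

For $|q|>R$ define $W(q)=q\exp\bigl(-\sum_{k\ge1}b_kq^{-k}/k\bigr)$, so that $W'/W=g$. Since every $\kappa(\gamma)$ is an integer, $W$ continues to a single-valued function on $\Omega$ without zeros. At $q=2R$, (\ref{momZ}) gives $Z/W^N=1+O(N2^{-\ell/2})$. The logarithmic derivative of $Z/W^N$ is $N(g_G-g)$. Integrate it from $2R$ to the points of $D$, along paths of bounded length in a fixed compact subset of $\Omega$. By (\ref{expclose}), this proves (i).

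\smallskip\noindent{\bf Part (ii).}
Suppose that $\Kq(v)$ is the disjoint union of two nonempty compact sets $K_1$ and $K_2$. Let $\gamma$ be the oriented boundary of the union of those closed squares of a fine grid that meet $K_1$. Then $\gamma$ is a cycle in $\Omega$. Its winding number takes only the values $0$ and $1$, and equals $1$ on $K_1$ and $0$ on $K_2$.

The boundary of each $K_i$ is a nonempty subset of $\Bq(v)$. So there are tori with arbitrarily large $\ell$ having a zero with $\ind_\gamma(\zeta)=1$, and (\ref{count}) gives $\kappa(\gamma)>0$. There are also tori with arbitrarily large $\ell$ having a zero with $\ind_\gamma(\zeta)=0$, and (\ref{count}) gives $\kappa(\gamma)<1$. This contradicts $\kappa(\gamma)\in\Z$.

\smallskip\noindent{\bf Part (iii).}
For real $v$ the domain $\Omega$ is invariant under conjugation. Suppose that $x_1<x_2<x_3$ are real, with $x_1,x_3\in\Kq(v)$ and $x_2\in\Omega$.

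Join $x_2$ to $2R$ by a path in $\Omega$. Reflect the parts of the path that lie below the real axis, and then push it slightly upward. We may thus assume that it lies in the open upper half-plane, apart from its endpoints. Together with its mirror image it forms a closed curve in $\Omega$, with winding number $\pm1$ about $x_3$ and $0$ about $x_1$. This is impossible, since $\Kq(v)$ is connected.

So $\Kq(v)\cap\R$ is a compact interval containing $0$. Its endpoints are boundary points of $\Kq(v)$, and hence lie in $\Bq(v)$.

\smallskip\noindent{\bf Part (iv).}
By (iii) it suffices to show that $3\notin\Omega$. We use Lenard's description of $3$-colorings by heights; see \cite{Lieb}.

Let $n\ge3$ be odd, and let $Y$ be the product of $d-1$ cycles of length $n$. Let $M$ be the matrix indexed by the proper colorings $\sigma$ of $Y$ with colors in $\Z/3\Z$, where $M(\sigma,\sigma')=1$ if $\sigma$ and $\sigma'$ differ at every site, and $M(\sigma,\sigma')=0$ otherwise. Then $M$ is real and symmetric. The product of $Y$ with a cycle of length $k\ge3$ has $\Tr M^k$ proper $3$-colorings.

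In a proper coloring, assign to an oriented edge $xy$ the increment $\pm1$ that is congruent to $\sigma(y)-\sigma(x)$ modulo $3$. The sum of the increments around a $4$-cycle is even, divisible by $3$, and at most $4$ in modulus. So it is zero.

Let $w(\sigma)$ be the sum of the increments along a fixed coordinate cycle of $Y$. It is odd, and hence nonzero. If $M(\sigma,\sigma')=1$, then summing over the $n$ squares between the two copies of this cycle gives $w(\sigma)=w(\sigma')$. Thus $M=M_+\oplus M_-$, according to the sign of $w$. The map $\sigma\mapsto-\sigma$ identifies $M_+$ with $M_-$.

Take $k=n+1$. This is even, so $M_+^k$ is positive semidefinite, and
\[
\Tr M^{2k}=2\Tr M_+^{2k}\le2\bigl(\Tr M_+^{k}\bigr)^2=\tfrac12\bigl(\Tr M^k\bigr)^2 .
\]
The two tori involved are balanced, because $2n+2\le3n$, and the second has twice as many sites as the first. If $3\in\Omega$, then (i) gives $\Tr M^{2k}/(\Tr M^k)^2\to1$ as $n\to\infty$. This is a contradiction.
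\qed

\section{Conclusions}\label{conclusions}

We have shown that on $\Z^d$ a piece of the zero locus that can be separated from the rest must carry an integer number of zeros per site. For the Ising ferromagnet this determines the shape of the support of the Lee--Yang measure at every temperature. It is one arc, which varies continuously with $T$ and, for $d\ge2$, is the whole circle exactly when $T\le T_c$. In the $q$ plane the same principle shows that the filled locus for tori is connected for every $v$, and that for chromatic zeros it contains $[0,3]$ when $d\ge2$.

Several questions are not settled here. We do not prove that the Lee--Yang measure is absolutely continuous, and the bounds in Theorem \ref{THM:LY}(iii) are far from the predicted edge exponents \cite{Fisher}. In the $q$ plane we do not prove that the zeros have a limiting measure, which is the problem raised in \cite{CR}. Nor do we prove the inequality $q_c(-1)\le3$ for the square lattice.

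\end{document}
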